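\documentclass{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\tpa}{{\sffamily TPA}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}

\title{Random nested subcubes for counting with a subquadratic number of samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Approximate counting is usually reduced to sampling by fixing the $n$
coordinates of a configuration one after another and estimating a conditional
probability at each step. This reduction takes order $n^2/\epsilon^2$ samples
to reach relative error $\epsilon$. Improvements have needed more than the
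ability to fix coordinates, for example a temperature parameter. Here it is
shown that nothing more is needed. For every distribution on words of length
$n$ over a fixed alphabet, $O(n^{4/3}\epsilon^{-2}\ln^4(n/\epsilon))$
conditional samples, requested in three rounds, are enough. The nested sets are
built at random from a single sample, and the estimates for many coordinates
read one shared stream of draws. Applications to counting and to estimating
total variation distance are given, as is a lower bound of order
$n/\epsilon^2$.
\end{abstract}

\section{Introduction}

Most randomized algorithms for counting are built from algorithms for sampling,
and their cost is the price of one sample times the number of samples needed.
Let $\Sigma$ be an alphabet of $q \geq 2$ symbols, and let
$f:\Sigma^n \rightarrow [0,\infty)$ be a weight that is not identically zero.
The quantity sought is
\begin{equation}
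\label{EQN:Z}
Z = \sum_{x \in \Sigma^n} f(x).
\end{equation}

Write $\mu = f/Z$. A {\em subcube query} names a set of coordinates $S$ and
values $x_S$ of positive probability, and returns an independent draw $Y$ from
$\mu$ conditioned on $Y_S = x_S$. A sampler for any class of problems that is
closed under fixing coordinates answers such queries. Matchings, bases of
matroids, list colorings and satisfying assignments are examples. Since
$Z = f(x)/\mu(x)$ for every $x$ of positive weight, it is enough to find the
probability of one point.

The standard approach writes $\mu(x)$ as a product of $n$ conditional
probabilities, and spends order $n/\epsilon^2$ samples on each factor. Every
sample contains $n$ symbols, and only one of them is read. The question taken
up here is whether this quadratic cost is unavoidable when nothing at all is
known about $\mu$.

It is not. The method below draws a point $X$ from $\mu$ and returns a number
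$\hat L$ with
\begin{equation}
\label{EQN:guarantee}
\E \min\{1, |\hat L + \ln \mu(X)|\} \leq \epsilon.
\end{equation}
For fixed $q$, and with no assumption on $\mu$, it can be used to:
\begin{itemize}
\item{Achieve (\ref{EQN:guarantee}) with an expected
$O(n^{4/3}\epsilon^{-2}\ln^4(n/\epsilon))$ subcube queries, made in three
rounds (Theorem~\ref{THM:main}).}
\item{Approximate $Z$ to relative error $\epsilon$ with the same order of
queries.}
\item{Find the total variation distance from $\mu$ to a known distribution, to
within $\epsilon$, with $O(n^{4/3}\epsilon^{-4}\ln^4(n/\epsilon))$ queries.}
\end{itemize}
Order $n/\epsilon^2$ queries are necessary for (\ref{EQN:guarantee}). So the
dependence on $\epsilon$ is optimal up to logarithms, while the exact exponent
of $n$ is not determined here.

\paragraph{Previous work} The reduction from counting to sampling is due to
Jerrum, Valiant and Vazirani~\cite{jvv}. With the variance analysis of Dyer and
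Frieze~\cite{df}, it takes $O(n^2/\epsilon^2)$ samples. The Tootsie Pop
Algorithm (\tpa) of Huber and Schott~\cite{hs} lets the samples choose the
nested sets. It estimates a log ratio of measures $\lambda$ from
$O(\lambda^2/\epsilon^2)$ draws, and this is again quadratic when $\lambda$ is
of order $n$.

For Gibbs distributions, \v{S}tefankovi\v{c}, Vempala and Vigoda~\cite{svv}
brought the number of samples down to nearly linear. Their bound has since been
sharpened, parallelized and complemented by lower
bounds~\cite{huber15,kolmogorov,hklyz,glyyz}. All of these algorithms draw
samples at a range of temperatures, which a sampler for $\mu$ and its
conditionals does not provide. Another line of work obtains subquadratic
running time for spin systems by exploiting decay of correlations and local
samplers for marginals~\cite{affgw,cclz}. It too relies on the structure of the
model.

Subcube queries are also studied in distribution testing~\cite{crs,bc}. There
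the probability of a point is the main subroutine for estimating distances,
and the resulting bounds are quadratic in $n$ or worse~\cite{bcpss,kmp}.
Adar~\cite{adar} showed that $\Theta(n^2/\epsilon^2)$ queries are necessary and
sufficient for this subroutine when $S$ must be a prefix of a fixed order. To
the best of our knowledge, no bound of $o(n^2)$ was known when $S$ is
arbitrary.

Several tools used below are borrowed. The fact that fixing random coordinates
removes correlations is the pinning lemma of Montanari~\cite{montanari} and
Raghavendra and Tan~\cite{rt}. Anari, Gao and Rubinstein~\cite{agr} used it in
the opposite direction, to sample in parallel given a counting oracle.
Averaging the chain rule over orders is the idea behind the area theorem of
coding theory~\cite{akt}. Harmonic sums of waiting times appear in inverse
binomial sampling~\cite{oam}. The division into levels follows multilevel Monte
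Carlo~\cite{giles}, and the allocation of trials follows Neyman~\cite{neyman}.

\paragraph{The shared stream method} As in {\tpa}, the nested
sets are chosen by a sample. Here the
sets are the subcubes obtained by revealing the coordinates of one sample $X$
in random order. Along this sequence the unrevealed coordinates are nearly
uncorrelated most of the time. So a separate estimate can be formed for
each of them, with all of the estimates reading the same draws, and their errors
largely cancel.

To use this, cut the order into windows of $b$ coordinates. Measuring a whole
window at once lowers the cost of sampling noise from $n^2$ to $n^2/b$. The
price is that the conditional probabilities drift as a window is crossed. The
drift is almost monotone, so a cheap pilot can find where it occurs, and it
then costs $b^2$. The two costs balance at $b = n^{2/3}$.

\subsection{Organization}
Section~\ref{SEC:method} sets up the method, and
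Section~\ref{SEC:applications} gives two applications.
Section~\ref{SEC:running} arranges the method in two phases and bounds its
error and cost. The variance estimate needed for this is proved in
Section~\ref{SEC:balanced}. Section~\ref{SEC:lower} contains the lower bound,
and Section~\ref{SEC:conclusions} lists what remains open.

Throughout, $n \geq 2$, $\epsilon \in (0,1/2]$, and $C$ is a constant that
depends only on $q$ and may change from line to line. Also
$H_j = 1 + 1/2 + \cdots + 1/j$ with $H_0 = 0$, and $z_- = \max\{-z,0\}$.

\section{The shared stream method}
\label{SEC:method}

The method is assembled from four ingredients.
\begin{enumerate}
\item{A draw $X$ from $\mu$. For a set of coordinates $S$, let $\mu^S$ be $\mu$
conditioned to agree with $X$ on $S$, and let $p_i^S$ be the law of coordinate
$i$ under $\mu^S$.}
\item{An independent uniform permutation $\sigma$ of the coordinates. With
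$S_t = \{\sigma(1),\ldots,\sigma(t)\}$, the subcubes
$A_t = \{y : y_{S_t} = X_{S_t}\}$ shrink from $A_0 = \Sigma^n$ to
$A_n = \{X\}$.}
\item{A window length $b = \lceil n^{2/3} \rceil$, and an independent offset $o$
uniform on $\{0,\ldots,b-1\}$. Put $K = \max\{\lfloor n/b \rfloor - 2, 0\}$ and
$t_k = o + (k-1)b$. For $1 \leq k \leq K$, define
\[
P_k = S_{t_k}, \qquad W_k = S_{t_k + b} \setminus S_{t_k}, \qquad
U_k = S_{t_k + 2b} \setminus S_{t_k + b}.
\]
These are the {\em past}, the {\em window}, and the {\em test set}. Fewer than
$3b$ coordinates lie in no window, and they are called {\em loose}.}
\item{The {\em levels} $m = 1,2,4,\ldots,M/2$, where $M$ is the least power of
two with $M \geq 16qn/\epsilon$.}
\end{enumerate}
The choice of $b$ gives
\begin{equation}
\label{EQN:b}
Kb \leq n, \qquad n \leq b^{3/2} \leq 3n.
\end{equation}

The target is $L = -\ln \mu(X)$. It is the sum of the window terms
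\[
L_k = \ln(\mu(A_{t_k})/\mu(A_{t_k + b}))
\]
and of one term $-\ln p^{S_t}_i(X_i)$ for each loose coordinate
$i = \sigma(t+1)$. A fact used repeatedly is that if $S$ is chosen
independently of $X$, then given $S$ and $X_S$ the point $X$ is itself a draw
from $\mu^S$.

\subsection{Estimating many coordinates at once}

The estimator rests on the series for the logarithm, which can also be read in
terms of {\tpa}. Fix $S$ and $i \notin S$, and let $s = p_i^S(X_i)$. Take a stream of draws from
$\mu^S$, and give each draw $y$ an independent uniform label $\zeta$ in
$[0,1]$. The sets $\{(y,\zeta) : y_i = X_i \text{ or } \zeta \leq \beta\}$
shrink continuously from measure 1 to measure $s$ as $\beta$ falls from 1 to 0.
Run {\tpa} on this family, obtaining each conditional draw by rejection from
the stream. The run takes a step whenever a label sets a new minimum, and it
ends at the first draw that matches $X_i$. By~\cite{hs}, the number of steps is
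Poisson with mean $-\ln s$.

The $j$th draw produces a step with probability $(1-s)^j/j$, which recovers the
series
\[
-\ln s = \sum_{j \geq 1} (1-s)^j/j.
\]
The stream does not depend on $i$, so one stream can serve all
coordinates. A few of the waits for a match will be very long, and so the series is cut into
dyadic pieces that are estimated separately.

For a distribution $p$ on $\Sigma$ and $a \in \Sigma$, let
\[
\phi_m(p,a) = \sum_{j=1}^{m-1} \frac{(1-p(a))^j}{j}
  + \frac{1}{m} \sum_{z \in \Sigma} (1-p(z))^m.
\]
Then $\phi_1 = q-1$. The second sum vanishes in the limit, and it is included
to make each piece a proper scoring rule in the sense of~\cite{gr}. The piece
at level $m$ is
\[
D_m(p,a) = \phi_{2m}(p,a) - \phi_m(p,a) = u(p(a)) + \sum_{z} v(p(z)),
\]
where, suppressing $m$ from the notation,
\[
u(s) = \sum_{j=m}^{2m-1} \frac{(1-s)^j}{j}, \qquad
v(s) = \frac{(1-s)^{2m}}{2m} - \frac{(1-s)^m}{m}.
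\]
Since $-s u'(s) = (1-s)^{m-1} - (1-s)^{2m-1}$, on $(0,1]$ these satisfy
\begin{equation}
\label{EQN:uv}
0 \leq u \leq (1-s)^m, \qquad -1/m \leq v \leq 0, \qquad
0 \leq -u' \leq 1/s, \qquad v' = -s u'.
\end{equation}

To estimate $D_m(p,a)$ from symbols $y_1,\ldots,y_{2m}$, let $\tau_z$ be the
first index at which $z$ occurs, or $\infty$ if there is none. Form
\begin{equation}
\label{EQN:firsthit}
\sum_{j=m}^{2m-1} \frac{\ind(\tau_a > j)}{j}
 + \sum_z \left[ \frac{\ind(\tau_z > 2m)}{2m} - \frac{\ind(\tau_z > m)}{m}
 \right],
\end{equation}
and let $\hat D_m(a;y_1,\ldots,y_{2m})$ be the average of (\ref{EQN:firsthit})
over all orderings of the $2m$ symbols. If $z$ occurs $c_z$ times, this amounts
to replacing $\ind(\tau_z > j)$ by $\binom{2m-c_z}{j}/\binom{2m}{j}$.

\begin{lem}
\label{LEM:score}
Let $a,y_1,\ldots,y_{2m}$ be independent draws from $p$. Then:
\begin{enumerate}
\item[(a)]{$\E[\hat D_m \mid a] = D_m(p,a)$.}
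\item[(b)]{$|\hat D_m| \leq q+1$ and $|\E D_m| \leq q/m$, and
$\E D_m^2 \leq \E \hat D_m^2 \leq 4q^2/m$.}
\item[(c)]{$\E|\phi_m(p,a) + \ln p(a)| \leq 2q/m$.}
\item[(d)]{If $p$ has full support, then $\E[\hat D_m \mid y_j]$ is constant
for each $j$.}
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) holds because $\Pr(\tau_z > j) = (1-p(z))^j$ for $j \leq 2m$.

In (\ref{EQN:firsthit}), the first sum lies between 0 and $\ind(\tau_a > m)$,
and the second between $-q/m$ and 0. Also
\begin{equation}
\label{EQN:missing}
\Pr(\tau_a > m) = \sum_z p(z)(1-p(z))^m \leq q/m.
\end{equation}
This gives (b), since averaging over orderings cannot raise the second moment.

For (c), use $\sum_{j \geq m}(1-s)^j/j \leq 1/(ms)$ and $\E[1/p(a)] \leq q$. The
second sum in $\phi_m$ is at most $q/m$.

For (d), let $e(z) = \E[\hat D_m \mid y_j = z]$, which by symmetry does not
depend on $j$. Take any vector $\delta$ with $\sum_z \delta(z) = 0$. Apply (a)
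with the $y$'s drawn from $p + \theta\delta$, differentiate at $\theta = 0$,
and average over $a$ drawn from $p$. The result is
\[
2m \sum_z \delta(z) e(z)
 = \sum_z \delta(z) \left[p(z) u'(p(z)) + v'(p(z))\right] = 0
\]
by (\ref{EQN:uv}). Hence $e$ is constant.
\end{proof}

For disjoint sets $S$ and $V$, and fresh draws $Y^1,\ldots,Y^{2m}$ from
$\mu^S$, write
\[
F_m(S;V) = \sum_{i \in V} D_m(p_i^S,X_i), \qquad
\hat F_m(S;V) = \sum_{i \in V} \hat D_m(X_i;Y_i^1,\ldots,Y_i^{2m}).
\]
Computing $\hat F_m(S;V)$ takes $2m$ queries, however large $V$ is.

\subsection{Crossing a window}

A {\em trial} for window $k$ at level $m$ has three steps.
\begin{enumerate}
\item{Choose $r$ uniformly from $\{0,\ldots,b-1\}$.}
\item{Choose a uniform subset $S$ of $W_k$ of size $r$, and let
$V = W_k \setminus S$.}
\item{Return $T_{k,m} = (b/|V|)\, \hat F_m(P_k \cup S;V)$.}
\end{enumerate}
The means of the trials add up to the window term, apart from a small error due
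to stopping the series.

\begin{thm}
\label{THM:identity}
For each window $k$,
\[
\E \left| (q-1)b + \sum_m \E[T_{k,m} \mid X,\sigma,o] - L_k \right|
 \leq \frac{2qb}{M}.
\]
\end{thm}

\begin{proof}
Reveal the coordinates of $W_k$ in any order. By the chain rule, $L_k$ is the
sum of the $b$ terms $-\ln p_i^{P_k \cup S}(X_i)$, where $S$ is the part of the
window revealed before $i$. Average this over all orders. After $r$ steps, $S$
is a uniform subset of size $r$, and $i$ is uniform in $V$. Therefore
\[
L_k = \E\left[ \frac{b}{|V|} \sum_{i \in V} -\ln p_i^{P_k \cup S}(X_i)
 \;\middle|\; X,\sigma,o \right].
\]
The levels telescope to $\phi_M - (q-1)$. So by Lemma~\ref{LEM:score}(a),
$(q-1)b + \sum_m \E[T_{k,m} \mid X,\sigma,o]$ is the same expression with
$\phi_M(p_i^{P_k \cup S},X_i)$ in place of the negative logarithm. Given the
sets and $X_{P_k \cup S}$, the symbol $X_i$ has law $p_i^{P_k \cup S}$, and
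Lemma~\ref{LEM:score}(c) applies.
\end{proof}

\section{Applications}
\label{SEC:applications}

Both applications use Theorem~\ref{THM:main} only through the guarantee
(\ref{EQN:guarantee}) and the bound on the number of queries.

\subsection{Approximate counting}

\begin{cor}
\label{COR:count}
Let $\delta \in (0,1/2]$. With
$O(n^{4/3}\epsilon^{-2}\ln^4(n/\epsilon)\ln(1/\delta))$ subcube queries and
$O(\ln(1/\delta))$ evaluations of $f$, one can compute $\hat Z$ such that
\[
\Pr\left((1+\epsilon)^{-1} \leq \hat Z/Z \leq 1+\epsilon\right) \geq 1 - \delta.
\]
\end{cor}

\begin{proof}
Run the method with accuracy $\ln(1+\epsilon)/10$, and return $f(X)e^{\hat L}$.
The logarithm of this differs from $\ln Z$ by $\hat L - L$. By Markov's
inequality, the difference exceeds $\ln(1+\epsilon)$ in absolute value with
probability at most $1/10$. Abandon any run that is about to use more than ten
times the bound on the expected number of queries. Each run then succeeds with
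probability at least $4/5$, and the median of $O(\ln(1/\delta))$ runs has the
required property.
\end{proof}

The sampler does not have to be exact. If every answer is within total
variation distance $\gamma$ of the correct law, then coupling the answers shows
that the failure probability rises by at most $\gamma$ times the number of
queries.

\subsection{Distance to a known distribution}

Suppose that $\mu$ is the output law of a sampler under test, and that $\nu$ is
the law it is meant to have.

\begin{cor}
If $\nu(x)$ can be evaluated for each $x$, then $\dtv(\mu,\nu)$ can be estimated
to within $\epsilon$, with probability at least $2/3$, from an expected
$O(n^{4/3}\epsilon^{-4}\ln^4(n/\epsilon))$ subcube queries to $\mu$.
\end{cor}

\begin{proof}
The distance is the mean of $\max\{1 - \nu(X)e^{L},0\}$. As a function of $L$,
this takes values in $[0,1]$ and has Lipschitz constant at most 1. So putting
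$\hat L$ in place of $L$, with accuracy $\epsilon/2$ in (\ref{EQN:guarantee}),
moves the mean by at most $\epsilon/2$. Average over $\lceil 3/\epsilon^2
\rceil$ independent runs and apply Chebyshev's inequality.
\end{proof}

\section{Running time}
\label{SEC:running}

It remains to decide how many trials each window should get. Equal shares are
wasteful. For a uniform word of a random linear code, the unrevealed symbols go
from uniform to determined within a few steps, and the window containing those
steps needs far more trials than the others. Such windows are detected by the
{\em pilot}
\[
G_{k,m} = \hat F_m(P_k;U_k) - \hat F_m(P_k \cup W_k;U_k),
\]
which measures how much the test set learns from the window. Let $\F$ be the
$\sigma$-field generated by $X$, $\sigma$, $o$ and the draws used in all of the
pilots.

Set $\eta = (\epsilon/n)^{\alpha}$ and $\Lambda = \ln(1/\eta)$, where
$\alpha \geq 1$ is a constant depending on $q$ that is chosen at the end of
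this section. Call $\mu$ {\em soft} if every symbol has probability at least
$\eta$ at every coordinate, whatever the values of the other coordinates. The
analysis is done for soft $\mu$ first, and the restriction is then removed.
Constants written $C$ do not depend on $\alpha$.

\begin{lem}
\label{LEM:variance}
Let $\mu$ be soft, and fix a level $m$. There are nonnegative $\F$-measurable
variables $J_{k,m}$ with
$\Var(T_{k,m} \mid \F) \leq 2G_{k,m}^2 + J_{k,m}$, and
\[
\sum_{k=1}^K \E J_{k,m} \leq \frac{Cn\Lambda}{m}, \qquad
\sum_{k=1}^K \E|G_{k,m}| \leq Cb\sqrt{\frac{\Lambda}{m}}.
\]
\end{lem}

The proof is the subject of Section~\ref{SEC:balanced}. The loose coordinates
are few enough to be treated one at a time, by means of the next lemma.

\begin{lem}
\label{LEM:loose}
If $c$ is binomial with parameters $N \geq 1$ and $s > 0$, then
\[
|\E(H_N - H_c) + \ln s| \leq \frac{1}{Ns}, \qquad \Var(H_c) \leq \frac{2}{Ns}.
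\]
\end{lem}

\begin{proof}
From $H_c = \int_0^1 (1-x^c)/(1-x)\,dx$ and a change of variable,
\[
\E H_c = \int_{1-s}^1 \frac{1-y^N}{1-y}\,dy
 = H_N - \sum_{j=1}^N \frac{(1-s)^j}{j}.
\]
The tail of the series is at most $1/(Ns)$. For the variance, let $c'$ be
binomial with parameters $N-1$ and $s$. The Efron--Stein inequality gives
\[
\Var(H_c) \leq Ns\,\E\frac{1}{(c'+1)^2}
 \leq 2Ns\,\E\frac{1}{(c'+1)(c'+2)} \leq \frac{2Ns}{N(N+1)s^2}. \qedhere
\]
\end{proof}

Let $N_0 = \lceil 400qb/\epsilon^2 \rceil$ and $\kappa = C_0 b
\Lambda^2/\epsilon^2$, where $C_0$ is a large constant depending on $q$.

\begin{description}
\item[Phase I] Draw $X$, $\sigma$ and $o$. Compute every pilot, and put
$g_{k,m} = \sqrt{m}\,|G_{k,m}| + \sqrt{b}$.
\item[Phase II] Let $\bar T_{k,m}$ be the average of
$\lceil \kappa g_{k,m}/m \rceil$ independent trials for window $k$ at level
$m$. For each loose coordinate $i = \sigma(t+1)$, take $N_0$ draws from
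$\mu^{S_t}$, and let $c_i$ be the number that match $X$ at $i$. Output
\[
\hat L = Kb(q-1) + \sum_{k,m} \bar T_{k,m}
 + \sum_{i \text{ loose}} (H_{N_0} - H_{c_i}).
\]
\end{description}

The queries fall into three rounds: one for $X$, one for the pilots, and one for
Phase II.

\begin{thm}
\label{THM:main}For every distribution $\mu$ on $\Sigma^n$, the output $\hat L$ satisfies
(\ref{EQN:guarantee}). The expected number of subcube queries is
$O(n^{4/3}\epsilon^{-2}\ln^4(n/\epsilon))$, where the constant depends only on
$q$.
\end{thm}

\begin{proof}
Suppose first that $\mu$ is soft. There are at most $C\Lambda$ levels. By
Lemma~\ref{LEM:variance} and (\ref{EQN:b}), at each level
\begin{equation}
\label{EQN:gsum}
\sum_k \E g_{k,m} \leq Cb\sqrt{\Lambda} + K\sqrt{b} \leq Cb\sqrt{\Lambda}.
\end{equation}

Given $\F$, the terms of $\hat L$ are independent. Since
$mG_{k,m}^2 \leq g_{k,m}^2$ and $g_{k,m} \geq \sqrt{b}$,
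\[
\Var(\bar T_{k,m} \mid \F)
 \leq \frac{m(2G_{k,m}^2 + J_{k,m})}{\kappa g_{k,m}}
 \leq \frac{2g_{k,m}}{\kappa} + \frac{mJ_{k,m}}{\kappa\sqrt{b}}.
\]
Take expectations and sum over $k$. As $n/\sqrt{b} \leq b$, the total is at
most $Cb\Lambda/\kappa$. Summing over the levels gives $Cb\Lambda^2/\kappa$,
which is at most $\epsilon^2/32$ when $C_0$ is large enough.

For a loose coordinate, $\E[1/p_i^{S_t}(X_i)] \leq q$. So by
Lemma~\ref{LEM:loose}, the loose terms add at most
$6qb/N_0 \leq \epsilon^2/32$ to the expected conditional variance. It follows
that
\[
\E\left|\hat L - \E[\hat L \mid \F]\right| \leq \epsilon/4.
\]
By Theorem~\ref{THM:identity} and Lemma~\ref{LEM:loose},
\[
\E\left|\E[\hat L \mid \F] - L\right| \leq \frac{2qn}{M} + \frac{3qb}{N_0}
 \leq \epsilon/4.
\]
Hence $\E|\hat L - L| \leq \epsilon/2$.

A pilot uses $4m$ queries and a trial uses $2m$. So the number of queries is at
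most
\begin{equation}
\label{EQN:cost}
1 + 3bN_0 + \sum_{k,m} (2\kappa g_{k,m} + 6m).
\end{equation}
By (\ref{EQN:gsum}), together with $KM \leq Cb^2/\epsilon$, this has mean at
most $Cb^2\Lambda^{7/2}/\epsilon^2$.

Now let $\mu$ be arbitrary. Define $\mu'$ by taking a draw from $\mu$ and
replacing each coordinate, independently with probability $q\eta$, by a uniform
symbol. Then $\mu'$ is soft, and $\delta = \dtv(\mu,\mu') \leq nq\eta$. The
algorithm never queries $\mu'$, which is used only for comparison.

Lemma~\ref{LEM:score}(b) gives $|G_{k,m}| \leq 2(q+1)b$ always. Replacing every
$|G_{k,m}|$ by this bound turns (\ref{EQN:cost}) into a fixed number
$N_* \leq C\Lambda^3(n/\epsilon)^3$. So the algorithm can be simulated as
follows. Choose $\sigma$, $o$ and the sets for all trials that might be needed.
Then draw $X$, answer all of the resulting queries (at most $N_*$ of them), and
read only the answers that are called for. In this simulation the sets queried
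are independent of $X$.

For a fixed $S$, consider the law that draws the coordinates in $S$ from $\mu$
and the rest from the conditional of $\mu'$. It is within $\delta$ of $\mu'$,
and so within $2\delta$ of $\mu$. In other words
\[
\E\, \dtv(\mu^S,(\mu')^S) \leq 2\delta
\]
when $X$ is drawn from $\mu$. Therefore the simulations for $\mu$ and $\mu'$
can be coupled so that $X$ and all answers agree, except with probability
$(2N_*+1)\delta$. Moreover $\min\{1,|\ln z|\} \leq 2|1-z|$ for $z > 0$, so
\[
\E \min\{1, |\ln \mu'(X) - \ln \mu(X)|\}
 \leq 2\sum_x |\mu(x) - \mu'(x)| = 4\delta.
\]

Passing from $\mu'$ to $\mu$ thus adds at most $(2N_*+5)\delta$ to the left
side of (\ref{EQN:guarantee}). It adds at most $N_*(2N_*+1)\delta$ to the
expected number of queries. Now $N_* \leq C\alpha^3(n/\epsilon)^4$,
$\delta \leq nq(\epsilon/n)^\alpha$ and $n/\epsilon \geq 4$. So for $\alpha$
large enough in terms of $q$, we have $q\eta \leq 1$, and the two additions are
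at most $\epsilon/2$ and 1 respectively. With $\alpha$ fixed,
$\Lambda = O(\ln(n/\epsilon))$, and the theorem follows.
\end{proof}

\section{Well-balanced windows}
\label{SEC:balanced}

This section proves Lemma~\ref{LEM:variance}. So $\mu$ is soft, and the level
$m$ is fixed and dropped from $D$, $\hat D$, $F$, $\hat F$, $T$ and $G$.

For $i,j \notin S$, let $\rho_{ij}(S)$ be the maximal correlation of $Y_i$ and
$Y_j$ under $\mu^S$. This is the largest correlation between a function of
$Y_i$ and a function of $Y_j$, and $\rho_{ii}(S) = 1$. For $V$ disjoint from
$S$, set
\[
Q(S;V) = \sum_{i,j \in V,\ i \neq j} \rho_{ij}(S)^2.
\]
For $0 \leq t \leq n-2$, let $\omega_t$ be the mean of $\rho_{ij}(S_t)^2$, where
$i$ and $j$ are distinct uniform coordinates outside $S_t$.

The first lemma is a form of the pinning lemma~\cite{montanari,rt}. A
logarithmic potential takes the place of entropy, so that rare symbols are
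covered as well.

\begin{lem}
\label{LEM:pinning}
It holds that $\sum_{t=0}^{n-2} \omega_t \leq 2q\Lambda$. Consequently, for each
fixed $r \in \{0,\ldots,b\}$,
\begin{equation}
\label{EQN:offset}
\sum_{k=1}^K \E\, \omega_{t_k + r} \leq 2q\Lambda/b.
\end{equation}
\end{lem}

\begin{proof}
Condition on $\sigma$, let $i = \sigma(n)$, and put $\pi_t(a) = p_i^{S_t}(a)$
for $t \leq n-1$. For each symbol $a$ this is a martingale with values in
$[\eta,1]$. Let $j = \sigma(t+1)$. By the Cauchy--Schwarz inequality,
$\rho_{ij}(S_t)^2$ is at most the chi-square divergence of the joint law of the
two coordinates from the product of their marginals. That is,
\[
\rho_{ij}(S_t)^2 \leq \sum_a
 \frac{\E[(\pi_{t+1}(a) - \pi_t(a))^2 \mid X_{S_t}]}{\pi_t(a)}.
\]
For $s,s' \in (0,1]$,
\[
\ln s - \ln s' + \frac{s'-s}{s} \geq \frac{(s'-s)^2}{2s\max\{s,s'\}}
 \geq \frac{(s'-s)^2}{2s}.
\]
The linear term has mean zero along a martingale. So
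$\omega_t \leq 2\sum_a \E[\ln \pi_t(a) - \ln \pi_{t+1}(a)]$, and the sum over
$t$ telescopes to at most $2q\Lambda$.

For (\ref{EQN:offset}), note that $t_k + r \leq n-2$. Each value of $t$ equals
$t_k + r$ for at most one pair $(o,k)$, and each value of $o$ has probability
$1/b$.
\end{proof}

The next lemma controls the noise from sharing a stream. It is essential that
the correlations enter squared, and this is where Lemma~\ref{LEM:score}(d) is
needed.

\begin{lem}
\label{LEM:noise}
For fixed disjoint sets $S$ and $V$,
\[
\E[(\hat F(S;V) - F(S;V))^2 \mid X_S] \leq \frac{4q^2}{m}\left(|V| + Q(S;V)\right).
\]
\end{lem}

\begin{proof}
Condition on $X_S$ and write $Y^0 = X$, so that $Y^0,\ldots,Y^{2m}$ are
independent draws from $\mu^S$. Let
\[
\xi_i = \hat D(Y_i^0;Y_i^1,\ldots,Y_i^{2m}) - D(p_i^S,Y_i^0).
\]
Take the Hoeffding decomposition $\xi_i = \sum_I \xi_{i,I}$ over subsets $I$ of
$\{0,\ldots,2m\}$. Here $\xi_{i,I}$ depends only on the $Y_i^l$ with $l \in I$,
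and has mean zero in each of them separately. By Lemma~\ref{LEM:score}(a), the
terms for $I = \emptyset$ and $I = \{0\}$ vanish. By Lemma~\ref{LEM:score}(d),
so do the terms for the other singletons.

If $I \neq I'$, then $\E\,\xi_{i,I}\xi_{j,I'} = 0$, as is seen by integrating
out a draw $Y^l$ whose index lies in only one of the two sets. Next consider
conditional expectation given coordinate $i$, as an operator on mean zero
functions of coordinate $j$. Its norm is $\rho_{ij} = \rho_{ij}(S) \leq 1$, so
its $|I|$-fold tensor power has norm $\rho_{ij}^{|I|}$. Therefore
\[
|\E\,\xi_i\xi_j| \leq \sum_{|I| \geq 2} \rho_{ij}^{|I|}
 \|\xi_{i,I}\|_2 \|\xi_{j,I}\|_2 \leq \rho_{ij}^2 \|\xi_i\|_2 \|\xi_j\|_2.
\]
Lemma~\ref{LEM:score}(b) gives $\|\xi_i\|_2^2 \leq 4q^2/m$. Now sum over
$i,j \in V$.
\end{proof}

The third lemma says that revealing more of $X$ can hardly increase $F$.

\begin{lem}
\label{LEM:monotone}
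Let $S \subseteq S'$, and let $V$ be disjoint from $S'$. For $i \in V$, put
\[
\beta_i = \E[D(p_i^S,X_i) - D(p_i^{S'},X_i) \mid X_{S'}].
\]
Then $\beta_i \geq 0$, and
\[
\E[(F(S;V) - F(S';V))_-^2 \mid X_{S'}]
 \leq 34q\left(1 + \sqrt{Q(S';V)}\right) \sum_{i \in V} \min\{\beta_i,1/m\}.
\]
\end{lem}

\begin{proof}
Condition on $X_{S'}$ and fix $i$. Write $p = p_i^S$, $p' = p_i^{S'}$,
$\beta = \beta_i$ and $d(a) = D(p,a) - D(p',a)$. Means and variances of
functions of $a$ are taken under $p'$, which is the law of $X_i$. Let $I_z$ be
the interval between $p(z)$ and $p'(z)$. Using $v' = -su'$ and $u' \leq 0$,
\begin{equation}
\label{EQN:bregman}
\beta = \sum_z \int_{p'(z)}^{p(z)} (p'(z) - s)u'(s)\,ds
 = \sum_z \int_{I_z} |s - p'(z)|\,|u'(s)|\,ds \geq 0.
\end{equation}

The next step is to show that $\Var(d) \leq 8\beta$. Fix $z$. Let $w_1$ and
$w_2$ be the integrals of $|u'|$ over the parts of $I_z$ above and below
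$p'(z)/2$. On the first part $|u'| \leq 2/p'(z)$, and $I_z$ lies on one side of
$p'(z)$. So this part contributes at least $p'(z)w_1^2/4$ to
(\ref{EQN:bregman}). The second part contributes at least $p'(z)w_2/2$, and
$w_2 \leq 1$. Together they contribute at least
\[
p'(z)(w_1 + w_2)^2/8 = p'(z)\left(u(p(z)) - u(p'(z))\right)^2/8.
\]
Since $d(a)$ differs from $u(p(a)) - u(p'(a))$ by a constant, summing over $z$
proves the claim.

Now a function $\tilde d \leq d$ will be found with
\begin{equation}
\label{EQN:minorant}
\E\,\tilde d \geq 0, \qquad \Var(\tilde d) \leq 34q\min\{\beta,1/m\}.
\end{equation}
If $\beta \leq 2q/m$, take $\tilde d = d$. Otherwise let
$e(a) = u(p'(a)) + q/m$. By (\ref{EQN:uv}) and (\ref{EQN:missing}),
\[
d \geq -e, \qquad \E\,e \leq 2q/m, \qquad \Var(e) \leq q/m.
\]
Put $\lambda = 2q/(m\beta) < 1$ and $\tilde d = \lambda d - (1-\lambda)e$. Then
$\tilde d \leq d$, its mean is at least $\lambda\beta - 2q/m = 0$, and its
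variance is at most $16\lambda^2\beta + 2q/m \leq 34q/m$.

Do this for every $i$, and let $s_i^2 = \Var(\tilde d_i)$. The sum
$\sum_i \tilde d_i(X_i)$ has nonnegative mean and is at most
$F(S;V) - F(S';V)$. So the quantity to be bounded is at most the variance of
this sum. That variance is at most
\[
\sum_{i,j \in V} \rho_{ij}(S') s_i s_j
 \leq \left(1 + \sqrt{Q(S';V)}\right) \sum_{i \in V} s_i^2
\]
by the Cauchy--Schwarz inequality, and (\ref{EQN:minorant}) finishes the
argument.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LEM:variance}]
For each window $k$, consider its pilot $G$ and one trial $T$, made with $r$,
$S$ and $V$. Drop $k$ from the notation where possible. Given $o$ and $r$, the
sets $(P,S,V,U)$ form a uniformly random tuple of disjoint sets of sizes
$(t_k,r,b-r,b)$, and this tuple is independent of $X$. This symmetry will be
used several times. Note also that $\E[b^2/|V|] = bH_b \leq Cb\Lambda$.

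Write
\[
F_0 = F(P;U), \qquad F_S = F(P \cup S;U), \qquad F_1 = F(P \cup W;U),
\]
and define four errors:
\begin{align*}
R_1 &= |T - (b/|V|)F(P \cup S;V)|, &
R_2 &= |(b/|V|)F(P \cup S;V) - F_S|, \\
R_3 &= |G - (F_0 - F_1)|, &
R_4 &= (F_0 - F_S)_- + (F_S - F_1)_-.
\end{align*}
The main task is to show that
\begin{equation}
\label{EQN:R}
\sum_k \E R_l^2 \leq Cn\Lambda/m \qquad \text{for } l = 1,2,3,4.
\end{equation}

{\em The errors $R_1$ and $R_3$.} By Lemma~\ref{LEM:noise} and symmetry,
\[
\E R_1^2 \leq \frac{4q^2}{m}\,\E\left[\frac{b^2}{|V|} + b^2\omega_{t_k + r}\right],
\qquad
\E R_3^2 \leq \frac{8q^2}{m}\,\E\left[2b + b^2\omega_{t_k} + b^2\omega_{t_k+b}\right].
\]
Sum over $k$, using $Kb \leq n$ and (\ref{EQN:offset}). This gives
(\ref{EQN:R}) for $l = 1$ and $l = 3$.

{\em The error $R_2$.} Condition on $X$, $o$, $r$, $P \cup S$ and $V \cup U$.
The numbers $z_i = D(p_i^{P \cup S},X_i)$ for $i \in V \cup U$ are then fixed,
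and the division of this set into $V$ and $U$ is uniform. The average of the
$z_i$ over $V$ minus their average over $U$ has mean zero. By the usual formula
for sampling without replacement, its variance is at most
\[
\left(\frac{1}{|V|} + \frac{1}{b}\right) \frac{1}{|V| + b - 1}
 \sum_{i \in V \cup U} z_i^2.
\]
Since $\E z_i^2 \leq 4q^2/m$ for a uniform $i$ in $V \cup U$, it follows that
$\E R_2^2 \leq (16q^2/m)\,\E[b^2/|V|]$. This gives (\ref{EQN:R}) for $l = 2$.

{\em The error $R_4$.} For $t \leq n-1$, let $h_t = \E D(p_i^{S_t},X_i)$ with
$i = \sigma(n)$. This sequence is nonincreasing by Lemma~\ref{LEM:monotone},
and $|h_t| \leq q/m$ by Lemma~\ref{LEM:score}(b). Therefore
\begin{equation}
\label{EQN:drop}
\sum_k \E(F_0 - F_1) = b\sum_k \E(h_{t_k} - h_{t_k + b}) \leq 2qb/m.
\end{equation}

Apply Lemma~\ref{LEM:monotone} on the test set $U$, either to the pair
$P \subseteq P \cup S$ or to the pair $P \cup S \subseteq P \cup W$. In either
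case let $\gamma_k = \sum_{i \in U} \min\{\beta_i,1/m\}$, and let $Q_k$ be the
value of $Q$ that appears in the lemma. By symmetry and the monotonicity of $h$,
$\E\gamma_k \leq b\,\E(h_{t_k} - h_{t_k+b})$. Also $\gamma_k \leq b/m$ always.
So (\ref{EQN:drop}) and (\ref{EQN:offset}) give
\[
\sum_k \E\gamma_k \leq \frac{2qb}{m}, \qquad
\sum_k \E\gamma_k^2 \leq \frac{2qb^2}{m^2}, \qquad
\sum_k \E Q_k \leq 2qb\Lambda.
\]
By the Cauchy--Schwarz inequality,
\[
\sum_k \E\left[(1 + \sqrt{Q_k})\gamma_k\right]
 \leq \frac{2qb}{m} + \frac{2qb^{3/2}\sqrt{\Lambda}}{m}.
\]
Since $b^{3/2} \leq 3n$, this proves (\ref{EQN:R}) for $l = 4$.

{\em Conclusion.} For real $x$ and $y$, $|x| \leq |x+y| + x_- + y_-$. Taking
$x = F_0 - F_S$ and $y = F_S - F_1$ shows that
$|F_0 - F_S| \leq |F_0 - F_1| + R_4$. Hence
\[
|T - F_0| \leq |G| + R_1 + R_2 + R_3 + R_4.
\]
Both $F_0$ and $G$ are $\F$-measurable. So
$\Var(T \mid \F) \leq 2G^2 + J$, where
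\[
J = 2\,\E[(R_1 + R_2 + R_3 + R_4)^2 \mid \F],
\]
and (\ref{EQN:R}) gives the bound on $\sum_k \E J$.

Finally, $(F_0 - F_1)_- \leq R_4$, so $|G| \leq (F_0 - F_1) + R_3 + 2R_4$. By
(\ref{EQN:drop}), (\ref{EQN:R}) and the Cauchy--Schwarz inequality,
\[
\sum_k \E|G| \leq \frac{2qb}{m} + C\sqrt{\frac{Kn\Lambda}{m}}.
\]
By (\ref{EQN:b}), $Kn \leq n^2/b \leq b^2$, and the second bound of the lemma
follows.
\end{proof}

\section{A lower bound}
\label{SEC:lower}

Product distributions already force a linear number of queries, even for an
algorithm that may choose which point to report on. The argument is of a
standard kind, and is included to show how much room is left.

\begin{thm}
There are constants $c > 0$ and $n_0$ with the following property. Let
$n \geq n_0$, and suppose an algorithm makes at most $cn/\epsilon^2$ subcube
queries to a distribution on $\{-1,1\}^n$ and outputs a point $x$ and a number
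$\hat L$. Then for some product distribution $\mu$,
\[
\Pr(|\hat L + \ln \mu(x)| \leq \epsilon) \leq 1/4.
\]
\end{thm}

\begin{proof}
Let $\delta = a\epsilon/\sqrt{n}$ for a large constant $a$, and take $n_0$ large
enough that $\delta \leq 1/2$. Let $\theta_1,\ldots,\theta_n$ be independent
uniform signs, and $\mu(y) = \prod_i (1 + \delta\theta_i y_i)/2$. A subcube
query can be answered by overwriting some coordinates of an unconditional draw.
So it can be assumed that the algorithm sees $N$ independent draws, with
$N \leq cn/\epsilon^2$. Take $c = 1/(100a^2)$, so that $N\delta^2 \leq 1/100$.

Let $s_i$ be the sum of the $i$th coordinates of the draws, and let
$\delta' = \tanh^{-1}\delta$, which lies in $[\delta,2\delta]$. Given the draws,
the $\theta_i$ are independent, with log odds $2\delta's_i$. Now
$\E(\delta s_i)^2 \leq N\delta^2 + N^2\delta^4 < 1/50$. So with probability at
least $7/8$, at least half of the coordinates have $|\delta s_i| \leq 1$, and
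hence log odds at most 4 in absolute value.

On this event, $\sum_i x_i\theta_i$ is conditionally a sum of independent
bounded terms, with variance at least a constant times $n$. Up to an additive
constant, $\ln \mu(x)$ equals $\delta'\sum_i x_i\theta_i$. So success requires
the sum to land in a given interval of length at most $2\sqrt{n}/a$. By the
Berry--Esseen theorem this has probability $O(1/a + 1/\sqrt{n})$, which is at
most $1/8$ for $a$ and $n_0$ large. The success probability averaged over
$\theta$ is then at most $1/4$.
\end{proof}

Markov's inequality turns (\ref{EQN:guarantee}), together with a bound on the
expected number of queries, into an algorithm of the kind ruled out here. So
(\ref{EQN:guarantee}) requires $\Omega(n/\epsilon^2)$ queries in expectation.

\section{Conclusions and further work}
\label{SEC:conclusions}

The quadratic cost of the classical reduction comes from fixing the coordinates
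in a single order, and it disappears once any set of coordinates may be fixed.
The best possible exponent lies between 1 and $4/3$, and finding it remains
open. The loss in the present method comes from Lemma~\ref{LEM:variance}, which
allows a trial to vary by the entire drift across its window. Showing that most
of this variation is explained by the size of $S$ would permit longer windows.

When samples can be drawn at every temperature, the nearly linear methods
of~\cite{svv,huber15,kolmogorov} are still the better choice. Also, the
guarantee here is for a point drawn from $\mu$, which is all that counting
requires. Whether the probability of an arbitrary prescribed point can be found
with $o(n^2)$ queries is a separate question, and it bears on estimating the
distance between two unknown distributions.

\end{document}
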